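\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}{Lemma}
\newtheorem{rem}{Remark}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\Rea}{\operatorname{Re}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\bH}{\mathbf H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}

\title{Uniform pinching rigidity of minimal surfaces in spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C24, 53C42, 58J50}
\keywords{minimal surfaces; rigidity theorem; the Simon conjecture}

\begin{document}

\begin{abstract}
The Simon conjecture of 1980, recently proved by Ding, Ge and Li, says that a closed minimal surface in a unit sphere has constant Gaussian curvature $K$ if $K$ stays between two consecutive values $K(s)=2/(s(s+1))$. The ratio of these two values tends to $1$. We show that the quantization persists under a pinching independent of $s$ and of the codimension. There is an absolute constant $\varepsilon_0>0$ such that, if $0<K_{\max}\le(1+\varepsilon_0)K_{\min}$, then the mean value of $K$ is exactly some $K(s)$ and the surface is a twistor deformation of Calabi's $2$-sphere in $\mathbb S^{2s}$. A projective plane pinched in this way has constant curvature. The resulting lower bound for the oscillation of $K$ is optimal up to a constant factor.
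\end{abstract}
\maketitle

\section{Introduction}

In 1967, E. Calabi (cf. \cite{Cal}) found all minimal $2$-spheres of constant Gaussian curvature $K$ in $\mathbb S^N(1)$. There is one for each $s\in\mathbb N$. It spans $\mathbb S^{2s}$ and has $K=K(s)\coloneqq\frac{2}{s(s+1)}$. By the Gauss equation $2K=2-S$, the squared norm $S$ of its second fundamental form equals $S(s)\coloneqq2-2K(s)$. In 1980, U. Simon conjectured that a closed minimal surface with
\begin{equation}\label{simon}
K(s+1)\le K\le K(s),\quad\text{or equivalently}\quad S(s)\le S\le S(s+1),
\end{equation}
has constant curvature.

The cases $s=1,2$ are classical (cf. \cite{BKSS,KoS}). For $s=3$, Ding, Ge and Li bounded the oscillation $S_{\max}-S_{\min}$ from below (cf. \cite[Theorem A]{DGL1} and \cite{DGL2}). Building on the eigenvalue comparison of Lin, Wang and Xu (cf. \cite{LWX}), they then proved the conjecture for every $s$ (cf. \cite{DGL3}) and extended it to higher dimensions (cf. \cite{DGL4}). Condition \eqref{simon} confines $K_{\max}/K_{\min}$ to $[1,1+2/s]$. To the best of our knowledge, no quantization theorem in the literature allows a fixed pinching ratio.

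In this paper we prove such a theorem. Surfaces are connected, and $\overline K,\overline S$ denote mean values. A \emph{twistor deformation} of Calabi's sphere in $\mathbb S^{2s}$ is the minimal sphere obtained by applying an element of $SO(2s+1,\mathbb C)$ to its directrix curve (cf. \cite{Bar}).

\begin{mthm}\label{main}
There is an absolute constant $\varepsilon_0>0$ with the following property. Let $M$ be a closed surface minimally immersed into $\mathbb S^N(1)$ with $\overline K>0$ and
\begin{equation}\label{pinch}
K_{\max}-K_{\min}\le\varepsilon_0\overline K.
\end{equation}
Then there is an $s\in\mathbb N$ such that
\begin{itemize}
\item[(i)] $\overline K=K(s)$, that is, $\overline S=S(s)$;
\item[(ii)] $M$ spans a great sphere $\mathbb S^{2s}$, and its universal cover is a twistor deformation of Calabi's sphere in $\mathbb S^{2s}$;
\item[(iii)] if $M$ is not orientable, then $K\equiv K(s)$.
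\end{itemize}
\end{mthm}

This gives an oscillation bound in every gap, with no pointwise assumption on $S$.

\begin{mcor}\label{osc}
Let $M$ be a closed surface minimally immersed into $\mathbb S^N(1)$. If $S(s)<\overline S<S(s+1)$, then
\[
S_{\max}-S_{\min}>\varepsilon_0(2-\overline S)>\frac{\varepsilon_0s}{2}\big(S(s+1)-S(s)\big).
\]
\end{mcor}

The oscillation is therefore at least of order $s^{-2}$, whereas the whole interval \eqref{simon} has length of order $s^{-3}$. The order $s^{-2}$ is the best possible.

\begin{mthm}\label{sharp}
There is a constant $C$ such that for every large $s$ there is a minimal immersion $S^2\to\mathbb S^{2s}(1)$ with $S(s)<\overline S<S(s+1)$ and $S_{\max}-S_{\min}\le C(2-\overline S)$.
\end{mthm}

\begin{rem}
For spheres one cannot conclude that $K$ is constant. All small twistor deformations satisfy \eqref{pinch}, and for $s\ge2$ most of them are not congruent to Calabi's sphere.
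\end{rem}

\begin{rem}
The proof is by contradiction, and we do not compute $\varepsilon_0$. Thus Theorem \ref{main} contains the Simon conjecture for $s\ge2/\varepsilon_0$, but it does not replace \cite{DGL3} for small $s$. We have not been able to decide whether \eqref{pinch} can be weakened to $K>0$.
\end{rem}

Only a $C^0$ bound on $K$ is available in the proof. In Section \ref{sec2} we compute $\ip{x(p)}{x(q)}$ for nearby points of the immersion $x$. In Section \ref{sec3} an integral identity extends this information to whole geodesic segments. In Section \ref{sec4} we deduce that all geodesics almost close up, that the spectrum forms clusters, and that the coordinates of $x$ fill one cluster. Counting eigenvalues then determines the area. Theorem \ref{sharp} is proved in Section \ref{sec5}.

\section{Notations and Local formulas}\label{sec2}

\subsection{Minimal $2$-spheres}
Let $x:S^2\to\mathbb S^N(1)$ be a linearly full minimal immersion, and let $\partial,\bar\partial$ be the derivatives in a local complex coordinate. We use the following results of Calabi and Barbosa (cf. \cite{Cal,Bar}).
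\begin{itemize}
\item $N=2m$. The vectors $\partial^jx$, $j\ge1$, generate a smooth bundle $E$ of rank $m$, and $\mathbb C^{2m+1}=E\oplus\mathbb Cx\oplus\overline E$ orthogonally. Moreover $\partial E\subset E$ and $\bar\partial E\subset E\oplus\mathbb Cx$.
\item The area is $4\pi d$, where $d\in\mathbb N$ and $2d\ge m(m+1)$. Equality holds exactly for the twistor deformations of Calabi's sphere in $\mathbb S^{2m}$.
\end{itemize}
The next estimate is of a type studied by Ejiri and Karpukhin (cf. \cite{Eji,Kar}). We claim no novelty for it.

\begin{lem}\label{count}
The induced metric has at least $2d+m+1$ Laplace eigenvalues in $[0,2]$, counted with multiplicity.
\end{lem}
\begin{proof}
The subbundle $\overline E$ is holomorphic, and its second fundamental form has norm $|\partial x|$. Hence $\mathbb C^{2m+1}/\overline E$ has rank $m+1$ and degree $\mathrm{Area}/2\pi=2d$. By the Riemann--Roch theorem it has at least $2d+m+1$ independent holomorphic sections. Represent one of them by $Z=fx+Z_E$ with $Z_E\in E$. Then $\bar\partial Z\in\overline E$, which means $\bar\partial Z=f\bar\partial x$. The $x$-component of $\partial Z$ is $\partial f$, so
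\[
\int|\partial f|^2\le\int|\partial Z|^2=\int|\bar\partial Z|^2=\int|f|^2|\partial x|^2 .
\]
This says $\int|\nabla f|^2\le2\int|f|^2$. If $f=0$, then $Z$ is a constant vector orthogonal to $x$, and $Z=0$ by fullness. The min-max principle completes the proof.
\end{proof}

\subsection{The unit tangent bundle}\label{setting}
From here to the end of Subsection \ref{fill} we consider a sequence of such immersions and omit its index. We rescale the induced metric to a metric $g$ of area $4\pi$ on $M=S^2$, and $K,\Delta$ now refer to $g$. Then
\[
|x|=1,\qquad\Delta x=-\lambda^2x,\qquad|dx|^2=\lambda^2=2d .
\]
We assume that
\[
\epsilon\coloneqq\max|K-1|\to0\qquad\text{and}\qquad h\coloneqq1/\lambda\to0 .
\]
Constants $C$ do not depend on the member of the sequence. Terms $o(1)$ tend to zero along it, uniformly in all points involved. By effective uniformization (cf. \cite[Section 3]{KlS}), $g=e^{2w}g_0$ with $g_0$ the unit round metric and $\|w\|_\infty\le C\epsilon$. The equation $\Delta_0w=1-Ke^{2w}$ then gives
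\begin{equation}\label{unif}
\|w\|_{C^1}\le C\epsilon .
\end{equation}

We give $M$ and its unit tangent bundle $SM$ their natural probability measures. Let $X$ be the geodesic vector field, $V$ the generator of the fibre rotations, and $Y=[V,X]$. Their flows preserve the measure, $[V,Y]=-X$ and $[X,Y]=KV$. Let $\Omega_j\subset L^2(SM)$ be the space on which $V=ij$. The complex vector fields $B=-iX-Y$ and $B^*=-iX+Y$ raise and lower $j$ by one (cf. \cite{GK}), and on $\Omega_j$
\begin{equation}\label{comm}
B^*B=-(X^2+Y^2)-jK,\qquad BB^*=B^*B+2jK .
\end{equation}
An eigenfunction $f$ has \emph{frequency} $\mu\ge0$ if $\Delta f=-\mu^2f$. The following lemma is a quantitative use of the ladder in \cite{LWX}.

\begin{lem}\label{ladder}
Let $f$ be a real eigenfunction of frequency $\mu\ge8$, and put $\sigma_j=\sqrt{\mu^2-j(j+1)}$. There are smooth $f_j\in\Omega_j$ with $f_0=f$ and $f_{-j}=(-1)^j\bar f_j$ such that, for $|j|\le\mu/4$,
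\begin{gather}
\|Bf_j-\sigma_jf_{j+1}\|+\|B^*f_j-\sigma_{j-1}f_{j-1}\|\le C\epsilon j^2\mu^{-1}\|f\|,\label{lad1}\\
\|(X^2+Y^2+\mu^2)f_j\|\le Cj^2\|f\|,\quad(1-C|j|^3\mu^{-2})\|f\|\le\|f_j\|\le\|f\|.\label{lad2}
\end{gather}
\end{lem}
\begin{proof}
For $j\ge0$ let $A_j=B^*B|_{\Omega_j}$, let $B=U_jA_j^{1/2}$ be the polar decomposition, and set $f_{j+1}=U_jf_j$. By \eqref{comm}, $U_jA_j=(A_{j+1}+2(j+1)K)U_j$, so
\[
(A_{j+1}-\sigma_{j+1}^2)f_{j+1}=U_j(A_j-\sigma_j^2)f_j-2(j+1)(K-1)f_{j+1}.
\]
By induction, $\|(A_j-\sigma_j^2)f_j\|\le\epsilon j(j+1)\|f\|$. Dividing this bound by $\sigma_j$ bounds $(A_j^{1/2}-\sigma_j)f_j$. Dividing it by $\sigma_j^2$ bounds the component of $f_j$ in $\ker A_j$. Since $Bf_j=U_jA_j^{1/2}f_j$ and $B^*f_{j+1}=A_j^{1/2}f_j$, the estimates follow. Negative indices are handled by $\overline{Bf_j}=-B^*\bar f_j$.
\end{proof}

The \emph{Cauchy data} of $f$ along the geodesic of $z\in SM$, and those of a plane wave, are
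\[
\mathbf f_z(r)=\binom{f}{hYf}(e^{rX}z),\qquad
\mathbf e_r(\beta)=e^{i\lambda r\cos\beta}\binom{1}{-i\sin\beta}=\sum_j\mathbf e_{r,j}e^{ij\beta}.
\]
If $|\mu-\lambda|\le1$, $2\le J\le\sqrt\lambda$ and $\lambda|r|\le J/2$, then in $L^2(SM)$
\begin{equation}\label{add}
\Big\|\mathbf f(r)-\sum_{|j|\le J}\mathbf e_{r,j}f_j\Big\|\le C\big(J^4h^2+J^2h|\mu-\lambda|+e^{-J/10}\big)\|f\|.
\end{equation}
Indeed, $Yf=\frac\mu2(f_{-1}-f_1)$ gives this at $r=0$. We then apply $\partial_r-X$, which annihilates $\mathbf f$, and integrate in $r$. Here we use \eqref{lad1}, the relations $X=\frac i2(B+B^*)$ and $\partial_r\mathbf e_{r,j}=\frac{i\lambda}2(\mathbf e_{r,j-1}+\mathbf e_{r,j+1})$, and the Bessel function bound $|\mathbf e_{r,j}|\le C(e/4)^{|j|}$ for $|j|\ge J$.

Let $J\to\infty$ slowly. By orthogonality of the $\Omega_j$ and invariance of the measure,
\begin{equation}\label{aver}
\int_{SM}\mathbf f_z(r)\mathbf f_z(r')^{\mathrm T}dz=\|f\|^2\Big(\frac1{2\pi}\int_0^{2\pi}\mathbf e_r\mathbf e_{r'}^*\,d\beta+o(1)\Big)
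\end{equation}
when $\lambda(r-r')$ is bounded. The left side is $O(\|f\|^2)$ for all $r,r'$.

\subsection{The local formula}
Put $n=\lfloor\lambda^\eta\rfloor$, where $\eta>0$ is a small absolute constant. We write $O_*(h^a)$ for a function whose $L^2(SM)$ norm is at most $Cn^Ch^a$, the exponent of $n$ being independent of $\eta$. Only finitely many exponents occur, and we fix $\eta$ so that $n^Ch^{1/2}\to0$ for all of them. Let $\mathbf R_z(r,r')=\sum_\alpha\mathbf x^\alpha_z(r)\mathbf x^\alpha_z(r')^{\mathrm T}$, summed over the coordinates $x^\alpha$ of $x$.

\begin{prop}\label{local}
There are trigonometric polynomials $\varrho_z$ with $\sup_\beta|\varrho_z(\beta)|=O_*(h)$ such that, for $|r|,|r'|\le n^2h$,
\[
\mathbf R_z(r,r')=\frac1{2\pi}\int_0^{2\pi}(1+\varrho_z)\,\mathbf e_r\mathbf e_{r'}^*\,d\beta+O_*(h^2).
\]
\end{prop}
\begin{proof}
Apply Lemma \ref{ladder} to the coordinates to obtain $x_j:SM\to\mathbb C^{2m+1}$. We first claim that $\sup|x_j|\le Cn^C$ for $|j|\le n^3$. Project the first row of \eqref{add} onto $\Omega_j$, with $J=2n^3$ and $\lambda r=|j|$. We have $|x|=1$, and the Bessel function of order $|j|$ is at least $C^{-1}(1+|j|)^{-1/3}$ at $|j|$. Hence $|x_j|\le Cn+O_*(h^2)$. By \eqref{lad2} and Kato's inequality, $-\Delta|x_j|\le\lambda^2|x_j|+O_*(1)$. The local maximum principle on discs of radius $h$, which is uniform by \eqref{unif}, proves the claim.

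Let $\Gamma_{j,k}=\sum_\alpha x_j^\alpha x_k^\alpha\in\Omega_{j+k}$. By the claim and \eqref{lad1},
\begin{equation}\label{rec}
\begin{aligned}
hB\,\Gamma_{j,k}&=\Gamma_{j+1,k}+\Gamma_{j,k+1}+O_*(h^2),\\
hB^*\Gamma_{j,k}&=\Gamma_{j-1,k}+\Gamma_{j,k-1}+O_*(h^2).
\end{aligned}
\end{equation}
Put $q_j=\Gamma_{j,j}$. Then $q_0=1$ and $B^*q_{j+1}=Bq_j+O_*(h)$, while \eqref{comm} gives
\[
\|B^*q_j\|^2=\|Bq_j\|^2+4j\int K|q_j|^2
\]
(compare the Beurling transform in \cite{PSU}). By induction and conjugation,
\begin{equation}\label{start}
q_j=O_*(h)\quad(j\ne0),\qquad\Gamma_{j+1,j}=O_*(h^2).
\end{equation}

Fix an integer $a$ with $|a|\le5n^2$. Let $\gamma_t$ be the function $\Gamma_{j,k}$ with $j-k=t$ and $j+k\in\{a,a+1\}$, and put $p_t=\gamma_{t+1}+\gamma_{t-1}$. Let $\mathcal D$ be the self-adjoint operator on $\Omega_a\oplus\Omega_{a+1}$ equal to $hB$ on $\Omega_a$ and to $hB^*$ on $\Omega_{a+1}$. By \eqref{rec} and \eqref{start}, for $|t|\le n^3$,
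\[
p_{t+1}+p_{t-1}=\mathcal Dp_t+O_*(h^2),\quad p_{-t}=p_t=O_*(1),\quad p_0=O_*(h^2).
\]
Split $p_t=p_t'+p_t''$, where $p'_t$ is the spectral part with $|\mathcal D|\le2\cosh n^{-2}$. The equation at $t=0$ gives $p_1'=O_*(h^2)$. On this spectral interval the fundamental solutions of the recursion, which are Chebyshev polynomials, are $O(n^2)$ for $|t|\le5n^2$. So $p_t'=O_*(h^2)$ in that range. The other part satisfies
\[
2\cosh(n^{-2})\|p_t''\|\le\|p''_{t+1}\|+\|p''_{t-1}\|+Cn^Ch^2 .
\]
The discrete maximum principle gives $\|p_t''\|\le Cn^C\big(h^2+\cosh(t/n^2)/\cosh n\big)$. Thus $p_t=O_*(h^2)$ for $|t|\le5n^2$, that is, $\Gamma_{j+1,k}=-\Gamma_{j,k+1}+O_*(h^2)$. Together with \eqref{start}, this yields
\[
\sum_\alpha x_j^\alpha\overline{x_k^\alpha}=(-1)^k\Gamma_{j,-k}=\frac1{2\pi}\int_0^{2\pi}(1+\varrho)e^{i(j-k)\beta}d\beta+O_*(h^2)
\]
for $|j|,|k|\le2n^2$, where $\varrho=\sum_{0<|t|\le2n^2}(-1)^tq_te^{-2it\beta}$. Now use \eqref{add} with $J=2n^2$.
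\end{proof}

\section{An integral identity for the Cauchy data}\label{sec3}

\subsection{Moving the geodesic}
Fix $\tau\in(0,1)$ and let
\[
\cP=\{(r,k):|r|<\pi/2,\ |k|<1,\ \cos r\sqrt{1-k^2}>\tau\}.
\]
A point $(r,k)$ represents a geodesic that crosses a given one at the point $r$, at an angle with cosine $k$. We identify symbols with their Weyl quantizations on $L^2(\mathbb R)$, so that $k=-ih\partial_r$. We use the standard symbol calculus and Egorov's theorem (cf. \cite[Chapters 4 and 11]{Zwo}). A \emph{cutoff} is a fixed function $\chi\in C_c^\infty(\cP;[0,1])$, and $\chi\prec\chi'$ means that $\chi'=1$ near $\supp\chi$. Constants may now depend on $\tau$ and on the cutoffs.

Let $\omega(k)>0$ be smooth and even, constant for $|k|\ge1$, and equal to $\sqrt{1-k^2}$ for $k^2\le1-\tau^2$. Fix a real $\psi\in C_c^\infty(-3,3)$ equal to $1$ on $[-2,2]$, and regard $\mathbf f_z$ as an element of $L^2((-3,3);\mathbb C^2)$. The part of $f$ that crosses the geodesic of $z$ in one direction is
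\[
u_zf=\frac1{2\sqrt h}\big(\omega^{1/2},-i\omega^{-1/2}\big)\psi\mathbf f_z\in L^2(\mathbb R).
\]
Indeed, for $|\sin\beta|\ge\tau$,
\begin{equation}\label{plane}
\big(\omega^{1/2},\mp i\omega^{-1/2}\big)\mathbf e_r(\beta)=2|\sin\beta|^{1/2}\,1_{\{\pm\sin\beta<0\}}\,e^{i\lambda r\cos\beta}.
\end{equation}
For a real eigenfunction with $|\mu-\lambda|\le1$, formulas \eqref{aver} and \eqref{plane} give
\begin{equation}\label{aver2}
h\int_{SM}\|\chi u_zf\|^2dz=\|f\|^2\Big(\frac1{2\pi}\iint\chi^2\,dr\,dk+o(1)\Big).
\end{equation}

We move $z$ to $z_t$, $|t|\le2\pi$, by one of four measure preserving flows: $e^{tX}$, $e^{tY}$, $e^{tV}$, or the $2\pi$-periodic \emph{polar flow} $e^{\pi X/2}e^{tV}e^{-\pi X/2}$. Then
\[
\partial_t(e^{rX}z_t)=aX+GY+G'V,\qquad G''+KG=0,
\]
where primes denote $r$-derivatives. On $[-4,4]$ we have $G=G^0+o(1)$ in $C^2$, where $(a,G^0)$ is $(1,0)$, $(0,\cos r)$, $(0,\sin r)$ or $(0,\cos r)$, respectively. Multiply $G$ and $G^0$ by a fixed function in $C_c^\infty(-4,4)$ equal to $1$ on $[-3,3]$, and put
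\[
H=ak+\omega^{1/2}G\omega^{1/2},\qquad h\partial_tU(t)=iHU(t),\qquad U(0)=I .
\]
Define $H^0,U^0$ in the same way from $G^0$. Let $\Phi_t$ be the corresponding classical flow, $\dot r=-a-G^0\omega'$, $\dot k=(G^0)'\omega$. For $Y$ and for the polar flow, $\Phi_t$ describes great circles parametrized by longitude. It then preserves $\cos r\sqrt{1-k^2}$, and $\Phi_\pi=-\mathrm{id}$ on $\cP$.

Only two derivatives of $G$ are controlled, and the following rules suffice. Let $A$ be a constant plus an operator whose symbol is smooth and rapidly decreasing in $k$, uniformly with all derivatives. Its kernel decays rapidly on the scale $h$, so Taylor's formula and Schur's test give
\begin{equation}\label{rough}
[A,G]=O(h\|G\|_{C^1}),\qquad[A,G]=G'[A,r]+O(h^2\|G\|_{C^2}).
\end{equation}
Hence double commutators of $G$ with such operators are $O(h^2)$. Also $AGA'=O(h^2)$ if the symbols of $A$ and $A'$ have separated supports. In particular, $Q\coloneqq\frac ih[\chi,H]$ satisfies
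\begin{equation}\label{Q}
Q=O(1),\qquad\chi'Q=O(h),\qquad Q(1-\chi'')=O(h)\qquad(\chi'\prec\chi\prec\chi''),
\end{equation}
and $Q=o(1)$ if $\chi$ is invariant under $\Phi_t$.

\begin{lem}\label{evol}
If $f$ has frequency $\mu$ with $|\mu-\lambda|\le1$, then
\[
\chi\big(\partial_t-\tfrac ihH\big)u_{z_t}f=h^{-1/2}\mathcal E\,\mathbf f_{z_t},
\]
where the operator $\mathcal E$ depends on $f$ only through $\mu$, and $\|\mathcal E\|\le C(h+|\mu-\lambda|)$.
\end{lem}
\begin{proof}
Write $\psi\mathbf f_{z_t}=(\xi,\nu)^{\mathrm T}$. Since $Y^2f=-X^2f-\mu^2f$ and $VYf=-Xf$,
\[
h\partial_t\xi=iak\xi+G\nu,\qquad h\partial_t\nu=iak\nu+(kGk-h^2\mu^2G)\xi,
\]
up to terms supported in $|r|\ge2$, on which $\chi\omega^{\pm1/2}$ is $O(h^\infty)$. Put $b=\omega^2+k^2-1$. Applying $2AGA=A^2G+GA^2-[A,[A,G]]$ to $A=\omega$ and $A=k$, we get
\[
kGk-G=-\omega G\omega+\tfrac12(bG+Gb)+O(h^2).
\]
The symbol $b$ vanishes on $\cP$, so $\chi\omega^{-1/2}b=O(h^\infty)$. Also $\chi\omega^{-1/2}Gb=O(h^2)$, by \eqref{rough} and the identity $Gb=(k^2G+2ihkG'-h^2G'')(b/k^2)$. Finally, if $kGk-h^2\mu^2G$ is replaced by $-\omega G\omega$, the system becomes exactly $h\partial_tu=iHu$.
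\end{proof}

Put $\tilde h=h\log^2\lambda$.

\begin{lem}\label{trans}
Let $\chi_0,\chi_1$ be cutoffs. Suppose that $\Phi_s(\supp\chi_0)\subset\cP$ for $s$ between $0$ and $t$, and that $\chi_1=1$ near $\Phi_t(\supp\chi_0)$. Then $\chi_0U(t)^*(1-\chi_1)=O(\tilde h)$. Moreover, for $f$ as in Lemma \ref{evol},
\[
\chi_0u_zf=\chi_0U(t)^*\chi_1u_{z_t}f+h^{-1/2}\Big(\mathcal E'\mathbf f_z+\mathcal E''\mathbf f_{z_t}+\int_0^t\mathcal E_s\mathbf f_{z_s}ds\Big),
\]
with operators $\mathcal E',\mathcal E'',\mathcal E_s$ of norm $O(\tilde h+|\mu-\lambda|)$.
\end{lem}
\begin{proof}
We use exponential weights in the manner of Combes and Thomas (cf. \cite{CT}). Take a cutoff $\zeta\succ\chi_0$ with $\chi_1=1$ near $\Phi_t(\supp\zeta)$. The family $\widetilde U=U^{0*}U$ solves $\partial_t\widetilde U=iW\widetilde U$, where $W=h^{-1}U^{0*}(H-H^0)U^0$. By Egorov's theorem and \eqref{rough}, $[\zeta,W]=o(1)$ and $[\zeta,[\zeta,W]]=O(h)$. Let $\vartheta$ be the standard Gaussian density, let $R=4\log\lambda$, and set
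\[
W_R=\int e^{iR\sigma\zeta}We^{-iR\sigma\zeta}\vartheta(\sigma)\,d\sigma .
\]
Taylor's formula gives $W_R-W=O(\tilde h)$, so the propagator $\widetilde U_R$ of $W_R$ is $\widetilde U+O(\tilde h)$. By a shift of contour, $e^{-R\zeta}W_Re^{R\zeta}$ is the same integral with $\vartheta(\sigma-i)$ in place of $\vartheta(\sigma)$. It therefore differs from the self-adjoint operator $W$ by $o(R)$. It follows that $\|e^{-R\zeta}\widetilde U_Re^{R\zeta}\|\le e^{o(R)}$, and in terms of spectral projections of $\zeta$,
\[
\|1_{\zeta\le1/3}\,\widetilde U_R\,1_{\zeta\ge2/3}\|\le e^{-R/3+o(R)}\le h .
\]
Both $(1-\zeta)\chi_0$ and $(1-\chi_1)U^0\zeta$ are $O(h^\infty)$, hence so are $1_{\zeta<2/3}\chi_0$ and $(1-\chi_1)U^01_{\zeta>1/3}$. This proves the first assertion.

Next take $\chi'\prec\chi$ with $\chi'=1$ near all the sets $\Phi_s(\supp\chi_0)$. Then
\[
\partial_s(\chi_0U^*\chi u_{z_s}f)=\chi_0U^*\big(\chi(\partial_s-\tfrac ihH)+Q\big)u_{z_s}f,
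\]
and $\chi_0U^*Q=O(\tilde h)$ by the first assertion and \eqref{Q}. Integrate and use Lemma \ref{evol}.
\end{proof}

\subsection{Two kernels near the diagonal}
Regard $\mathbf x_z$ and $T_z\coloneqq u_zx$ as linear maps defined on $\mathbb C^{2m+1}$, and put
\[
D_z^+=T_zT_z^*-I,\qquad D_z^-=T_zT_z^{\mathrm T}.
\]
We treat both signs together, write $D=D^\pm$, and identify operators with their kernels. Define
\[
(A\otimes A')D^+=AD^+A'^*,\qquad(A\otimes A')D^-=AD^-A'^{\mathrm T},
\]
and let $A^{(1)}=A\otimes I$, $A^{(2)}=I\otimes A$. We use the notations
\[
y=r^{(1)}-r^{(2)},\qquad\kappa=k^{(1)}-k^{(2)},\qquad\bH=H^{(1)}\mp H^{(2)},
\]
where $H$ belongs to the flow of $Y$. For the sign $+$, $\kappa$ commutes with $y$. For the sign $-$, $\kappa=-2ih\partial_y$. Norms and inner products of kernels are taken in $L^2(SM\times\mathbb R^2)$, and
\[
\cN(\chi,\chi')\coloneqq\|(\chi\otimes\chi')D\| .
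\]

We need a crude bound first. Cut $(-3,3)$ into intervals $\mathcal I$ of length about $nh$. For Schatten norms,
\[
\|\mathbf x_z\|_{4}^2=\|\mathbf x_z^*\mathbf x_z\|_{2}\le\sum_{\mathcal I}\|\mathbf x_z^*1_{\mathcal I}\mathbf x_z\|_{2}=\sum_{\mathcal I}\|\mathbf R_z\|_{L^2(\mathcal I\times\mathcal I)}.
\]
By Proposition \ref{local} and the decay of Bessel functions, this has norm $O(n^{-1/3})$ in $L^2(SM)$. A cutoff has Hilbert--Schmidt norm $O(h^{-1/2})$. Both $\tilde hh^{-1}n^{-1/3}$ and $\tilde hh^{-1/2}$ tend to zero. So, by H\"older's inequality for Schatten norms, \emph{operator errors of size $O(\tilde h)$ contribute $o(1)$ to the kernels below}. For example, if $(\chi_0,\chi_1)$ and $(\chi_0',\chi_1')$ are as in Lemma \ref{trans}, for the same flow and time, then
\begin{equation}\label{move}
\cN(\chi_0,\chi_0')\le C\cN(\chi_1,\chi_1')+o(1).
\end{equation}

Put $\dot y=\frac ih[y,\bH]$ and $\dot\kappa=\frac ih[\kappa,\bH]$. By \eqref{rough}, $\frac ih[r,H]=-G\omega'+O(h)$ and $\frac ih[k,H]=G'\omega+O(h)$. Hence, for both signs,
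\begin{equation}\label{dots}
\begin{aligned}
-\dot y&=G^{(2)}(\omega'^{(1)}-\omega'^{(2)})+\omega'^{(1)}(G^{(1)}-G^{(2)})+O(h),\\
\dot\kappa&=G'^{(2)}(\omega^{(1)}-\omega^{(2)})+\omega^{(1)}(G'^{(1)}-G'^{(2)})+O(h).
\end{aligned}
\end{equation}
Each difference in parentheses is a bounded difference quotient times $\kappa$ or $y$.

Let $\rho=\rho_0(y/nh)$, where $\rho_0$ is a smooth step function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Multiplication by $\rho$ or $\rho/y$ preserves microlocal supports up to $O(h^\infty)$, because its symbol expansions with cutoffs run in powers of $1/n$. For a cutoff $\chi$ set
\[
\Theta=(\chi\otimes\chi)D,\qquad\Psi=\rho\,\Theta,\qquad\mathcal S=\big(Y-\tfrac ih\bH\big)\Psi .
\]

\begin{lem}\label{trunc}
We have $\|\Theta\|\le2\|\Psi\|+o(1)$ and $\mathcal S=\rho\,(Q\otimes\chi+\chi\otimes Q)D+o(1)$.
\end{lem}
\begin{proof}
Let $\Theta^\circ=\rho_1(y/nh)\Theta$, where $\rho_1\in C_c^\infty(-4,4)$ equals $1$ on $[-3,3]$. To compute $\Theta$ and $\kappa\Theta$ at $(r,r')$ with $|y|\le4nh$, apply Proposition \ref{local} at $e^{rX}z$. The kernels of $\chi\omega^{\pm1/2}$ decay rapidly on the scale $h$. So we may replace $\mathbf R$ by the integral in that proposition, with an error $h^{-1}O_*(h^2)$.

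By \eqref{plane}, this integral contributes $O(h^\infty)$ for the sign $-$. For the sign $+$ it contributes $\chi(1+b(k))\chi$, where $\sup|b|=O_*(h)$, and the term $\chi^2$ cancels against $I$. The kernel of $\chi b\chi$ is $O(h^{-1}\sup|b|)$, and that of $\kappa(\chi b\chi)=[k,\chi b\chi]$ is $O(\sup|b|)$. Integrating over the strip, we obtain
\begin{align*}
&\|\Theta^\circ\|\le Cn^Ch^{1/2},\quad\|\kappa\Theta^\circ\|\le Cn^Ch^{3/2}&&\text{for the sign }+,\\
&\|\Theta^\circ\|\le Cn^Ch^{3/2}&&\text{for the sign }-.
\end{align*}
Since $|\Theta(r,r')|=|\Theta(r',r)|$, the first assertion follows.

Lemma \ref{evol} and $-\frac ih[H,\chi^2]=Q\chi+\chi Q$ give
\[
\big(Y-\tfrac ih\bH\big)\Theta=(Q\otimes\chi+\chi\otimes Q)D+o(1).
\]
It remains to show that $h^{-1}[\rho,\bH]\Theta=o(1)$. By the decay of the kernel of $H$ we may replace $\Theta$ by $\Theta^\circ$. For the sign $-$ we are done, since $\bH$ is bounded. For the sign $+$, expand $\rho$ in a Fourier integral and use
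\[
\tfrac ih[e^{i\sigma y},\bH]=i\int_0^\sigma e^{i(\sigma-\sigma')y}\,\dot y\,e^{i\sigma'y}d\sigma' .
\]
As $\kappa$ commutes with $y$, \eqref{dots} yields
\[
\|h^{-1}[\rho,\bH]\Theta^\circ\|\le\frac C{nh}\big(\|\kappa\Theta^\circ\|+\|y\Theta^\circ\|+h\|\Theta^\circ\|\big)\le Cn^Ch^{1/2}.\qedhere
\]
\end{proof}

\subsection{The integral identity}
Up to small errors, $\Psi$ is carried by pairs of geodesics that never cross. On a sphere there are no such pairs. For nearby geodesics we express this by the following identity, which imitates E. Hopf's integration of the Riccati equation over $SM$ (cf. \cite{Hop}).

\begin{lem}\label{ricc}
Put $\phi=y^{-1}\Psi$ and $\theta=y^{-1}\kappa\Psi$. Then
\begin{equation}\label{identity}
\Rea\ip{\dot y\phi}{\theta}-\Rea\ip{\dot\kappa\phi}{\Psi}=\Rea\ip{\mathcal S}{\theta+\kappa\phi}.
\end{equation}
If $\chi$ is supported in a sufficiently small fixed neighborhood of $(0,0)$, then $\|\Psi\|\le C\|\mathcal S\|+o(1)$.
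\end{lem}
\begin{proof}
The derivative of $\Rea\int_{\mathbb R^2}\kappa\phi\,\overline\Psi$ along $Y$ has integral zero over $SM$. Thus $\Rea\ip{Y\Psi}{\theta+\kappa\phi}=0$. Substitute $Y\Psi=\mathcal S+\frac ih\bH\Psi$ and use
\begin{align*}
\ip{\tfrac ih\bH\Psi}{\theta}&=\ip{\tfrac ih\kappa\bH\phi}{\Psi}-\ip{\dot y\phi}{\theta},\\
\Rea\ip{\tfrac ih\bH\Psi}{\kappa\phi}&=-\Rea\ip{\tfrac ih\bH\kappa\phi}{\Psi}.
\end{align*}
This proves \eqref{identity}.

For the sign $+$ we have $\theta=\kappa\phi$. For the sign $-$ we have $\theta=\kappa\phi-2ih\phi/y$, and integration by parts gives
\[
\Rea\ip{\kappa\phi}{\theta}=\|\kappa\phi\|^2+2h^2\|\phi/y\|^2,\qquad\|\theta\|^2=\|\kappa\phi\|^2+8h^2\|\phi/y\|^2 .
\]
In both cases $\|\kappa\phi\|\le\|\theta\|$ and $\Rea\ip{\kappa\phi}{\theta}\ge\frac14\|\theta\|^2$.

Suppose that $\supp\chi$ lies within distance $\delta$ of the origin. There $G=\omega=1$, $G'=\omega'=0$ and $G''=\omega''=-1$, all up to $O(\delta)+o(1)$. The kernels $\kappa\phi$ and $y\phi=\Psi$ are microlocalized in $\supp\chi\times\supp\chi$, and $h\|\phi\|\le\|\Psi\|/n$. So \eqref{dots} gives
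\[
\|\dot y\phi-\kappa\phi\|+\|\dot\kappa\phi+\Psi\|\le(C\delta+o(1))(\|\theta\|+\|\Psi\|)+o(1),
\]
with $C$ independent of $\chi$. For small $\delta$ the left side of \eqref{identity} is therefore at least $\frac18(\|\theta\|^2+\|\Psi\|^2)-o(1)$. The right side is at most $2\|\mathcal S\|\|\theta\|$.
\end{proof}

\begin{thm}\label{HS}
For every cutoff $\tilde\chi$ and both signs, $\cN(\tilde\chi,\tilde\chi)=o(1)$.
\end{thm}
\begin{proof}
First let $v\ne v'$ be points of $\cP$. We claim that $\cN(\chi_0,\chi_0')=o(1)$ for cutoffs supported close enough to $v$ and $v'$. Let $\Phi_t$ belong to $Y$. The difference of the $r$-coordinates of $\Phi_tv$ and $\Phi_tv'$ is not identically zero, and it changes sign under $t\mapsto t+\pi$. By \eqref{move} we may assume that it is positive at $t=0$. Choose $\chi$ equal to $1$ near both orbits, and integrate
\[
\partial_t\big((\chi_0U^*\otimes\chi_0'U^*)\Psi_{z_t}\big)=(\chi_0U^*\otimes\chi_0'U^*)\mathcal S_{z_t}
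\]
over $[0,\pi]$. By Lemma \ref{trans} we may insert $\chi'\otimes\chi'$ before $\mathcal S$, for some $\chi'\prec\chi$. The right side is then $o(1)$, by Lemma \ref{trunc} and \eqref{Q}. The boundary term at $t=0$ is $(\chi_0\otimes\chi_0')D+o(1)$, since $\rho=1$ near $(v,v')$. The one at $t=\pi$ is $o(1)$ by Lemma \ref{trans}, since $\rho=0$ near $(-v,-v')$. This proves the claim.

Now fix a cutoff $\chi$ that is invariant under $\Phi_t$, equals $1$ near the origin, and has support as small as Lemma \ref{ricc} requires. Any $(r,k)\in\cP$ is moved inside $\cP$ to $(0,k)$ by the classical flow of $X$, and then to $(0,0)$ by that of $V$. So \eqref{move} gives $\cN(\chi_0,\chi_0')\le C\cN(\chi,\chi)+o(1)$ for cutoffs supported close to a single point. Combining this with the claim and a fine partition of unity, we get
\begin{equation}\label{cover}
\cN(\tilde\chi,\tilde\chi)\le C\cN(\chi,\chi)+o(1)\quad\text{for every cutoff }\tilde\chi .
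\end{equation}
Take $\chi''\succ\chi$. Since $\chi$ is invariant, $Q=o(1)$. Hence Lemmas \ref{trunc} and \ref{ricc}, \eqref{Q} and \eqref{cover} give
\[
\cN(\chi,\chi)\le C\|\mathcal S\|+o(1)\le o(1)\,\cN(\chi'',\chi'')+o(1)\le o(1)\,\cN(\chi,\chi)+o(1).
\]
Thus $\cN(\chi,\chi)=o(1)$, and \eqref{cover} completes the proof.
\end{proof}

\begin{cor}\label{op}
For every cutoff $\chi$, in operator norm and uniformly in $z\in SM$,
\begin{equation}\label{unit}
(\chi T_z)(\chi T_z)^*=\chi^2+o(1),\qquad(\chi T_z)(\chi T_z)^{\mathrm T}=o(1).
\end{equation}
Moreover, there is an absolute constant $C_0$ such that eventually
\begin{equation}\label{bessel}
\sum_\alpha|\ip{\varphi}{x^\alpha}|^2\le C_0h\|\varphi\|^2\quad\text{for all }\varphi\in L^2(M).
\end{equation}
\end{cor}
\begin{proof}
Let $\chi\prec\chi'$, and let $t_0>0$ be small. The set of points $e^{t_3V}e^{t_2Y}e^{t_1X}z$ with $|t_i|\le t_0$ has measure bounded below. By Theorem \ref{HS} it contains a point $z'$ at which \eqref{unit} holds for $\chi'$. Apply Lemma \ref{trans} three times and use $\|\mathbf x_z\|\le C$. We obtain a unitary $U$ with $\chi T_z=\chi U^*\chi'T_{z'}+o(1)$ and $\chi U^*\chi'=\chi U^*+o(1)$. This gives \eqref{unit} at $z$.

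Now take $\tau=1/2$ and a fixed $\chi\ne0$. For $f=\sum c_\alpha x^\alpha$ with $|c|=1$, \eqref{unit} and \eqref{aver2} give $\|f\|^2\le C_0h$. The dual statement is \eqref{bessel}.
\end{proof}

\section{The spectrum of a pinched minimal sphere}\label{sec4}

\subsection{The geodesics almost close up}
\begin{lem}\label{zoll}
There are a constant $L=2\pi+o(1)$ and smooth functions $\ell,a,b$ on $SM$ such that
\begin{equation}\label{return}
e^{\ell(z)X}z=e^{b(z)V}e^{a(z)Y}z,\qquad\ell=L+o(h),\qquad|a|+|b|=o(\sqrt h).
\end{equation}
\end{lem}
\begin{proof}
Use the polar flow, for which $z_{2\pi}=z$ and $\Phi_{2\pi}=\mathrm{id}$. Let $\chi_0\prec\chi_1$ with $\chi_0=1$ near the origin. Lemma \ref{trans} gives $\chi_0T_z=\chi_0U(2\pi)^*\chi_1T_z+o(1)$. Multiplying on the right by $(\chi_1T_z)^*$ and using \eqref{unit}, we find
\begin{equation}\label{mono}
U(2\pi)\chi_0=\chi_0+o(1).
\end{equation}

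The base points of $e^{rX}z_t$ form geodesic polar coordinates, in which $g=dr^2+G^2dt^2$. The geodesic leaving $t=r=0$ orthogonally to the meridian solves
\[
\dot r_t=-G\omega'(k_t),\qquad\dot k_t=G'\omega(k_t),\qquad r_0=k_0=0 .
\]
Its length $\ell_t$ satisfies $\dot\ell_t=G/\omega=G\omega+k_t\dot r_t$. By Gronwall's inequality, $r_t,k_t=o(1)$. Put
\[
\gamma_t(r)=(\pi h)^{-1/4}\exp\Big(\frac{i\ell_t+ik_t(r-r_t)}h-\frac{(r-r_t)^2}{2h}-\frac{it}2\Big).
\]
We have $H=\frac12(G\omega+\omega G)+O(h^2)$. Expand $G$ and $\omega$ to second order at $(r_t,k_t)$. The Hessian of $G\omega$ is $-I+o(1)+O(|r|+|k|)$, and $((r-r_t)^2+(k-k_t)^2)\gamma_t=h\gamma_t$. Therefore, in $L^2(\mathbb R)$,
\begin{align*}
H\gamma_t&=\Big(G(r_t)\omega(k_t)+\dot k_t(r-r_t)-\dot r_t(k-k_t)-\frac h2\Big)\gamma_t+o(h)\\
&=-ih\partial_t\gamma_t+o(h).
\end{align*}
So $U(2\pi)\gamma_0=\gamma_{2\pi}+o(1)$, and \eqref{mono} gives $\gamma_{2\pi}=\gamma_0+o(1)$. This forces
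\[
|r_{2\pi}|+|k_{2\pi}|=o(\sqrt h),\qquad e^{i\ell_{2\pi}/h}=-1+o(1).
\]
These quantities depend smoothly on $z$, and $SM$ is connected. Hence $\ell_{2\pi}$ has oscillation $o(h)$. We have proved \eqref{return} with $X$ and $Y$ interchanged, and a rotation of the fibres by $\pi/2$ gives the stated form.
\end{proof}

\subsection{Clusters and their dimensions}
Let $\cC_l$ be the span of the real eigenfunctions with $l\le L\mu/2\pi<l+1$, and put $\mu_l=2\pi(l+\frac12)/L$. Clustering of eigenvalues is classical for periodic geodesic flows (cf. \cite{Wei}). We need a form that uses only the bound on $K$, and we obtain it from a lift to $SM$ similar to Wolpert's (cf. \cite{Wol}).

\begin{prop}\label{cluster}
For $1\le l\le2\lambda$, every frequency $\mu$ occurring in $\cC_l$ satisfies $|\mu-\mu_l|\le o(1)+C/l$, uniformly in $l$.
\end{prop}
\begin{proof}
We may assume that $\mu$ exceeds a large constant. Let $f$ be a real eigenfunction of frequency $\mu$, and put
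\[
F=\sum_{|j|\le\mu^{3/5}}c_jf_j,\qquad c_j=e^{-j^2/2\mu}.
\]
By \eqref{lad2}, $\|F\|^2$ is comparable to $\sqrt\mu\|f\|^2$. Taylor's formula gives
\begin{align*}
\sigma_{j-1}c_{j-1}+\sigma_jc_{j+1}&=\big(2\mu-1+O(\mu^{-1}+j^4\mu^{-3})\big)c_j,\\
\sigma_{j-1}c_{j-1}-\sigma_jc_{j+1}&=O(1+|j|)\,c_j .
\end{align*}
By \eqref{lad1} and the orthogonality of the $\Omega_j$,
\begin{equation}\label{lift}
\|XF-i(\mu-\tfrac12)F\|\le C(\epsilon+\mu^{-1})\|F\|,\quad\|YF\|+\|VF\|\le C\sqrt\mu\|F\|.
\end{equation}

In the frame $X,Y,V$, the Jacobi equation shows that $e^{tX}$ has differential $I+o(1)$ when $t=2\pi+o(1)$. The same holds for $e^{tY}$ and $e^{tV}$ when $t=o(1)$. Differentiating \eqref{return} and comparing components, we get $d\ell,da,db=o(1)$. Join $z$ to $e^{LX}z$ by following $Y$ for time $a(z)$, then $V$ for time $b(z)$, then $X$ for time $L-\ell(z)$. All intermediate maps of $SM$ have degree one and differential $I+o(1)$. So they are diffeomorphisms with Jacobian $1+o(1)$, and
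\[
\|F\circ e^{LX}-F\|\le o(\sqrt h)(\|YF\|+\|VF\|)+o(h)\|XF\|=o(1)\|F\| .
\]
Comparing with \eqref{lift}, we obtain $|e^{i(\mu-1/2)L}-1|\le o(1)+C/\mu$, which proves the proposition.
\end{proof}

\begin{lem}\label{growth}
Eventually $\dim\cC_{l+1}\ge\dim\cC_l+2$ for all $0\le l\le2\lambda$.
\end{lem}
\begin{proof}
For any fixed $l_0$, \eqref{unif} and the min-max principle show that eventually $\dim\cC_l=2l+1$ for $l\le l_0$. It therefore suffices to prove, for a large fixed $l_0$, that
\begin{equation}\label{convex}
\dim\cC_{l+1}+\dim\cC_{l-1}\ge2\dim\cC_l\qquad(l_0\le l\le2\lambda).
\end{equation}
Write $\mu=\mu_l$, and let $\delta$ denote any quantity of size $o(1)+C/l$. Let $p_1,p_2,p_3$ be the coordinate functions of the round sphere and $P_1,P_2,P_3$ their $g_0$-gradients. These fields are conformal, so
\[
[\Delta,p_a]=2e^{-2w}(P_a-p_a),\qquad[\Delta,P_a]=2(P_aw-p_a)\Delta .
\]
Put $Z_a^\pm=p_a\mp P_a/\mu$. For $f\in\cC_l$, \eqref{unif} and Proposition \ref{cluster} give
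\[
\|(\Delta+\mu^2\pm2\mu)Z_a^\pm f\|\le\delta\mu\|f\| .
\]
Hence $Z_a^\pm f$ lies within $\delta\|f\|$ of $\cC_{l\pm1}$.

For $f,f'\in\cC_l$ of norm at most $1$, integration by parts gives
\begin{align*}
\ip{Z_1^+f}{Z_2^+f'}&=\ip{Z_2^-f}{Z_1^-f'}+O(\mu^{-1}),\\
\|Z_a^\pm f\|^2&=\|p_af\|^2+\mu^{-2}\|P_af\|^2+O(\mu^{-1}).
\end{align*}
Moreover $p_1^2+p_2^2=1-p_3^2$, $(P_1f)^2+(P_2f)^2\ge p_3^2|df|_{g_0}^2$, and $\int p_3^2|df|_g^2=\mu^2\int p_3^2f^2+O(\mu)$. Consequently
\[
\|Z_1^+f+Z_2^+f'\|^2+\|Z_2^-f-Z_1^-f'\|^2\ge(1-\delta)(\|f\|^2+\|f'\|^2).
\]
Projecting the two functions on the left onto $\cC_{l+1}$ and $\cC_{l-1}$, we obtain an injective map $\cC_l\oplus\cC_l\to\cC_{l+1}\oplus\cC_{l-1}$. This proves \eqref{convex}.
\end{proof}

\subsection{The cluster of the coordinate functions}\label{fill}
\begin{prop}\label{full}
Eventually the cluster $\cC_{l_*}$ containing the coordinates $x^\alpha$ is spanned by them. In particular, $\dim\cC_{l_*}=2m+1$.
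\end{prop}
\begin{proof}
Otherwise, along a subsequence, $\cC_{l_*}$ contains a real eigenfunction $f$ with $\|f\|=1$ that is orthogonal to all $x^\alpha$. By Proposition \ref{cluster} its frequency is $\lambda+o(1)$. In this proof $C_1$ denotes constants independent of $\tau$.

We use the polar flow. Choose cutoffs $\chi\prec\chi_1\prec\chi_2\prec\chi_3$ that are functions of $\cos r\sqrt{1-k^2}$, with $\chi=1$ where this quantity is at least $2\tau$. The injectivity radius is $\pi+o(1)$ by Klingenberg's estimate. So for each $z$ the polar coordinates $(t,r)$, $|r|<\pi/2-\tau$, describe an embedded annulus. Let $f^\sharp$ be the real function equal to $(\chi\psi f_{z_t})(r)$ on this annulus and to $0$ elsewhere, where $f_z$ is the first component of $\mathbf f_z$. By \eqref{aver}, and by Fubini's theorem for the part outside the annulus,
\[
\int_{SM}\|f-f^\sharp\|^2dz\le C_1\tau+C_1\int_{-\pi/2}^{\pi/2}\int_0^{2\pi}(1-\chi(r,\cos\beta))^2d\beta\,dr+o(1),
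\]
which is eventually at most $C_1\sqrt\tau$. By this, \eqref{aver2} and Chebyshev's inequality, we can choose $z$ so that
\[
\|f-f^\sharp\|\le C_1\tau^{1/4},\quad\sqrt h\|\chi_3u_zf\|\le C_1,\quad\|\mathbf f_z\|^2+\int_0^{2\pi}\|\mathbf f_{z_t}\|^2dt\le C_1 .
\]

Let $\varphi$ be $f$, or $\sum c_\alpha x^\alpha$ with $c$ a real unit vector. Then $\psi\varphi_{z_t}=2\sqrt h\Rea(\omega^{-1/2}u_{z_t}\varphi)$, and the measure on the annulus is $G\,dr\,dt/4\pi$. Hence
\[
\ip{\varphi}{f^\sharp}=\sqrt h\Rea\int_0^{2\pi}\ip{u_{z_t}\varphi}{v_t}\,dt+O(h^\infty),\qquad v_t=\frac1{2\pi}\omega^{-1/2}G\chi\psi f_{z_t}.
\]
By \eqref{rough}, $v_t=\chi_1v_t+O(h\|\mathbf f_{z_t}\|)$. Use Lemma \ref{trans} to pass from $z_t$ back to $z$, and put $v=\int_0^{2\pi}U(t)^*\chi_1v_t\,dt=O(1)$. We obtain
\begin{equation}\label{repr}
\ip{\varphi}{f^\sharp}=\sqrt h\Rea\ip{u_z\varphi}{\chi_2v}+\mathcal R,
\end{equation}
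where $\mathcal R=o(1)$ for $\varphi=f$, and $\mathcal R=O(\tilde h)$ in the other case.

Since $f\perp x^\alpha$, \eqref{repr} and \eqref{bessel} show that the vector $\zeta=T_z^*\chi_2v$ satisfies $|\Rea\zeta|\le C_1\tau^{1/4}+o(1)$. By \eqref{unit},
\[
2|\Rea\zeta|^2=|\zeta|^2+\Rea\sum_\alpha\zeta_\alpha^2=\|\chi_2v\|^2+o(1).
\]
So $\|\chi_2v\|\le C_1\tau^{1/4}+o(1)$. Taking $\varphi=f$ in \eqref{repr} now gives
\[
1-C_1\tau^{1/4}\le\sqrt h\|\chi_3u_zf\|\,\|\chi_2v\|+o(1)\le C_1\tau^{1/4}+o(1),
\]
which is a contradiction for small $\tau$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
By the Gauss--Bonnet formula, the universal cover of $M$ is a sphere. It is linearly full in some $\mathbb S^{2m}$ and has area $4\pi d$, and $\overline K=1/d$. Assertions (i) and (ii), with $s=m$, follow once we know that $2d=m(m+1)$. Suppose that no $\varepsilon_0$ guarantees this. Then there is a sequence with $2d>m(m+1)$ for which $\epsilon\to0$ after the rescaling of Subsection \ref{setting}.

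Suppose first that $\lambda$ is bounded along a subsequence. We may assume that $d$ and $m$ are constant. By \eqref{unif}, a subsequence of the maps $x$ converges uniformly to a map from the round sphere to $\mathbb S^{2m}$ with $\Delta_0x=-2d\,x$. Hence $2d=s(s+1)$ for some $s$. The limit is a harmonic sphere of constant energy density, so it is a minimal immersion of constant curvature $K(s)$. By Calabi's theorem it spans $\mathbb S^{2s}$. Thus $m\ge s$, which contradicts $2d>m(m+1)$.

Therefore $\lambda\to\infty$. By Lemma \ref{count}, Lemma \ref{growth} and Proposition \ref{full}, eventually
\[
2d+m+1\le\sum_{l\le l_*}\dim\cC_l\le(2m+1)+(2m-1)+\dots+1=(m+1)^2 .
\]
This again contradicts $2d>m(m+1)$, and (i) and (ii) are proved.

For (iii), identify the universal cover conformally with the round sphere so that the deck transformation is the antipodal map $\iota$. Let $\xi$ be the directrix curve of $x$, and $\xi_s$ that of Calabi's sphere. M\"obius transformations act on $\xi_s$ through $SO(2s+1,\mathbb C)$, so (ii) gives $\xi=A\xi_s$ with $A$ in this group. Both immersions are invariant up to sign under the antiholomorphic map $\iota$. Hence $\xi\circ\iota=\bar\xi$ and $\xi_s\circ\iota=\bar\xi_s$ as projective curves. It follows that $A^{-1}\bar A$ fixes the rational normal curve $\bar\xi_s$ pointwise. So it is a scalar matrix in $SO(2s+1,\mathbb C)$, namely $I$. Thus $A$ is real, and $x$ is congruent to Calabi's sphere. \qed

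\medskip
Corollary \ref{osc} follows from (i) and the identity $S(s+1)-S(s)=\frac4sK(s+1)$.

\section{The order of the oscillation}\label{sec5}

Minimal spheres of area $2\pi(s^2+s+2)$ in $\mathbb S^{2s}$ are known (cf. \cite{Bar,Li}). We construct a rotationally symmetric one by Darboux transformations, in a form that makes its curvature easy to estimate.

\begin{proof}[Proof of Theorem \ref{sharp}]
Let $p(z)=c(1-z^2)^{s-1}$ be a probability density on $[-1,1]$, and put $P(z)=\int_{-1}^1|z-z'|p(z')\,dz'$. Then $P''=2p$ and $(1-z^2)P''+2szP'-2sP=0$. Set $z=\tanh t$ and
\[
k_j=j,\quad\phi_j=\cosh^jt\quad(0\le j<s),\qquad k_s=s+1,\quad\phi_s=P(z)\cosh^{s+1}t .
\]
Put $W_j=2\sum_{i\le j}\partial_t^2\log\phi_i$, so that $W_j=j(j+1)\cosh^{-2}t$ for $j<s$. Each $\phi_j$, $j\ge1$, is even and positive and solves $\partial_t^2\phi_j+W_{j-1}\phi_j=k_j^2\phi_j$. For $j=s$ this is the equation for $P$. By Darboux's lemma,
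\[
\psi(t,k)=(\partial_t-\partial_t\log\phi_s)\cdots(\partial_t-\partial_t\log\phi_1)e^{kt}
\]
solves $\partial_t^2\psi+W_s\psi=k^2\psi$.

For $k=k_j$, the first $j$ factors turn $e^{kt}$ into a multiple of $1/\phi_j$, and each further factor reverses parity. So $\psi_j=\psi(\cdot,k_j)$ is bounded and has parity $(-1)^{s-j}$. Since $\psi(-t,k)=(-1)^s\psi(t,-k)$, the product $\psi(t,k)\psi(-t,k)$ is a monic polynomial of degree $s$ in $k^2$. Lagrange interpolation at $k_0^2,\dots,k_s^2$ gives
\[
\sum_{j=0}^sc_j^2\psi_j^2=1,\qquad c_j=\prod_{i\ne j}|k_j^2-k_i^2|^{-1/2}.
\]
Thus $x=(c_j\psi_j(t)e^{ik_j\theta})_{0\le j\le s}$ takes values in $\mathbb S^{2s}\subset\mathbb R\times\mathbb C^s$. It satisfies $\Delta x=-2x$ for the metric
\[
\tfrac12W_s(dt^2+d\theta^2)=\tfrac12\Lambda g_0,\qquad\Lambda=s^2+s+2+2\Delta_0\log P,
\]
provided that $\Lambda>0$.

We have $P\ge P(0)\ge C^{-1}s^{-1/2}$ and $|P^{(j)}|\le Cs^{(j-1)/2}$ for $1\le j\le4$. Hence $(\log P)^{(j)}=O(s^{j/2})$, and
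\[
\Lambda=s^2+O(s),\qquad\partial_z\Lambda=O(s^{3/2}),\qquad\partial_z^2\Lambda=O(s^2).
\]
For large $s$ the metric is therefore smooth and positive on $S^2$, and the bounded solution $x$ extends smoothly over the poles. It is a harmonic sphere with $|dx|^2=2$, hence an isometric minimal immersion. Its area is $2\pi(s^2+s+2)$, so $\overline K=2/(s^2+s+2)$ lies strictly between $K(s+1)$ and $K(s)$. Finally,
\[
K=\frac{2-\Delta_0\log\Lambda}{\Lambda}=O(s^{-2}),
\]
so that $K_{\max}-K_{\min}\le C\overline K$.
\end{proof}

\end{document}
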